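\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,cite,hyperref}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\MS}{SS}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\mhom}{\mu hom}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\title{A Vanishing Theorem for the Index of Quantized Canonical Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

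\begin{document}
\maketitle

\begin{abstract}
We study Weinstein's question whether the quantization of a homogeneous canonical transformation between closed manifolds can have nonzero index. In all dimensions $n\ge3$, we prove that the index is zero for every transformation if the manifold contains a rationally nontrivial $2$-sphere. On an arbitrary manifold, it is zero for every transformation that comes from a diffeomorphism over some open set.
\end{abstract}

\tableofcontents

\section{Introduction}

Given closed manifolds $M,N$ and a homogeneous canonical transformation $\varphi:T^*M\setminus0\to T^*N\setminus 0$, we consider its quantizations, that is, the scalar elliptic Fourier integral operators
\begin{equation}\label{fio}
\Phi:L^2(M)\longrightarrow L^2(N)
\end{equation}
of order zero associated with $\varphi$. They are Fredholm operators.

Such operators are the building blocks of the $G$-operators $\sum_g D_g\Phi_g$ with pseudodifferential coefficients $D_g$. The elliptic theory of these sums was first developed for groups of diffeomorphisms \cite{AL,NSS,Pe} and later for groups of canonical transformations \cite{SSS,SS1,GKN}. For isometric linear canonical transformations of $T^*\R^n$, Savin and Schrohe \cite{SS2} obtained a complete index formula. In their setting the $\Phi_g$ are metaplectic operators and hence unitary. For nonlinear transformations, the existence of invertible $\Phi_g$ is a hypothesis of the theory. Already for a single transformation it is equivalent to the equality $\ind\Phi=0$.

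The index of \eqref{fio} was introduced by Weinstein \cite{We1,We2}, who asked how to compute it and whether it can be different from zero. The first question, known as the Atiyah--Weinstein problem, was solved by Epstein and Melrose \cite{EM} for $M=N$, and by Leichtnam, Nest and Tsygan \cite{LNT} and Epstein \cite{Ep} in general; for families see \cite{Fam}. The index is a characteristic number of the manifold $W_\varphi$ obtained by gluing the two coball bundles along $\varphi$. This formula does not settle the second question, since little is known about the gluing maps that are realized by contact transformations. Zelditch \cite{Ze} showed that the analogous Toeplitz index vanishes for automorphisms of tori. To our knowledge, there has been neither an operator \eqref{fio} of nonzero index with $\dim M>1$ nor a general vanishing theorem in high even dimensions.

In this article we prove such a theorem (Theorem~\ref{main}). If a finite cover of $M$ contains a $2$-sphere that is nontrivial in rational homology, then \emph{all} Pontryagin numbers of $W_\varphi$ vanish for \emph{every} $\varphi$, and so does the index. This applies, for instance, to all simply connected manifolds with $b_2>0$. We deduce the same conclusion on every manifold for transformations that are induced by a diffeomorphism over some open set. The remaining case, of a general transformation on a manifold without such a sphere, is left open.

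The proof has two ingredients. First, we quantize $\varphi$ by a constructible sheaf $K$ on $N\times M$ (Theorem~\ref{quant}). Guillermou, Kashiwara and Schapira \cite{GKS} did this for transformations isotopic to the identity, whose index is trivially zero. Here no isotopy is available. We start from Guillermou's doubling construction \cite{Gu,NS,KL} and push the unwanted second copy of the graph to infinity along the geodesic flow, cf.\ \cite{Ku}. The obstructions vanish for degree reasons, much as in the invariance results of \cite{CFO}. The $2$-sphere is used to twist the sheaves so that no local systems exist, a device that we borrow from Floer theory \cite{Ri,AFO}.

Second, we prove a formula of Riemann--Roch type for the $L$-class of the self-dual sheaf $\mhom(K,K)$ (Theorem~\ref{RR}). It is obtained by sheafifying algebraic $K$-theory over the cotangent bundle, in the spirit of Beilinson \cite{Be}, and comparing it with $L$-theory. Together, the two results identify the rational cohomology ring and Pontryagin classes of $W_\varphi$ with those of a sphere bundle.

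\section{Canonical Transformations and Their Index}

Throughout, $M$ and $N$ are closed connected manifolds of dimension $n\ge 3$. We fix a metric on $M$ and write $T^*_0M=T^*M\setminus0$ and $S^*M=T_0^*M/\R_+$.

\paragraph{The glued manifold.}
Let
$$
W_\varphi=T^*N\cup T^*M,\qquad \zeta\in T^*_0M\text{ being identified with }\varphi(\zeta/|\zeta|^2).
$$
This is a closed orientable manifold of dimension $2n$. It is the union of the two coball bundles along $Y=S^*M\simeq S^*N$, and it depends only on the isotopy class of $\varphi$. For the identity of $T^*_0M$ we get the sphere bundle $W_{\id}=S(T^*M\oplus\R)$, which is an oriented boundary.

The projections of $Y$ to $M$ and $N$ are $(n-1)$-connected. In particular, a finite cover of $M$ determines covers of $N$ and $W_\varphi$ and a lift of $\varphi$.

\paragraph{The Atiyah--Weinstein formula.}
By \cite{EM,LNT,Ep}, for a suitable orientation, one has $\ind\Phi=\langle e^\theta\widehat A(W_\varphi),[W_\varphi]\rangle$, where the class $\theta\in H^2(W_\varphi;\mathbb C)$ vanishes on both coball bundles. Since $H^1(M)\to H^1(Y)$ is onto, the Mayer--Vietoris sequence gives $\theta=0$. Thus
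\begin{equation}\label{AW}
\ind\Phi=\langle\widehat A(W_\varphi),[W_\varphi]\rangle .
\end{equation}

\section{The Vanishing Theorem}

\begin{theorem}\label{main}
Let $\varphi:T^*_0M\to T^*_0N$ be a homogeneous canonical transformation, where $n\ge3$. Suppose that one of the following conditions holds:
\begin{itemize}
\item[$(a)$] for some finite cover $\widetilde M$ of $M$, the Hurewicz map $\pi_2(\widetilde M)\to H_2(\widetilde M;\Q)$ is nonzero;
\item[$(b)$] over some nonempty open subset of $M$, the map $\varphi$ is the lift of a diffeomorphism onto an open subset of $N$.
\end{itemize}
Then all Pontryagin numbers of $W_\varphi$ vanish, and $\ind\Phi=0$ for every quantization $\Phi$ of $\varphi$.
\end{theorem}

\begin{example}
Condition $(a)$ places no restriction on $\varphi$. It holds for all simply connected closed K\"ahler or symplectic manifolds. It also holds for all products with $S^2$ and all connected sums with $S^2\times S^{n-2}$, so any finitely presented fundamental group can occur. Condition $(b)$ places no restriction on $M$. It holds if $M=N$ and $\varphi$ is the identity near one cotangent fiber.
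\end{example}

\begin{corollary}
Under the assumptions of Theorem~\ref{main}, $\varphi$ has a unitary quantization.
\end{corollary}
\begin{proof}
Adding a smoothing operator of finite rank makes $\Phi$ invertible. Then $\Phi(\Phi^*\Phi)^{-1/2}$ is a unitary quantization.
\end{proof}

The rest of the article is devoted to the proof of Theorem~\ref{main}. The plan is to compare $W_\varphi$ and $W_{\id}$ through a self-dual sheaf on a singular space that maps to both.

\section{Twisted Sheaves}

\paragraph{Microlocal preliminaries.}
We refer to \cite{KS} for the facts in this paragraph. A sheaf is an object of the derived $\infty$-category of sheaves of $\Q$-vector spaces. All functors, including $\Hom$ and $\Gamma$, are derived. We write $F\ge a$ or $F\le a$ if the cohomology of $F$ lies in these degrees. Manifolds are real analytic, constructible means bounded and $\R$-constructible, and $F^\vee=\sHom(F,\Q)$.

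The microsupport $\MS(F)\subset T^*X$ of a constructible sheaf on $X$ is Lagrangian of pure dimension. Its part at infinity is denoted by $\MS^\infty(F)\subset S^*X$. For constructible $F,G$, the conic sheaf $\mhom(F,G)$ on $T^*X$ is supported in $\MS(F)\cap\MS(G)$. For the zero section $i$ we have
$$
i^*\mhom(F,G)=\sHom(F,G),\qquad i^!\mhom(F,G)=F^\vee\otimes G .
$$
This gives Sato's triangle, in which $\dot\pi:T^*_0X\to X$ is the projection:
\begin{equation}\label{sato}
F^\vee\otimes G\longrightarrow\sHom(F,G)\longrightarrow\dot\pi_*\mhom(F,G).
\end{equation}
Near a point $\xi$ of a smooth Legendrian $\Lambda$, a constructible sheaf with $\MS^\infty\subset\Lambda$ is microlocally a sum of shifts of one \emph{simple} sheaf. If $F,G$ are simple along $\Lambda$, then $\mhom(F,G)$ is a shifted local system of rank one there, dual to $\mhom(G,F)$, and $\mhom(F,F)=\Q$. A morphism $F\to G$ whose germ in $\mhom(F,G)_\xi$ is nonzero is a microlocal isomorphism at $\xi$, which means that $\xi$ is not in the microsupport of its cone.

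\paragraph{Twists.}
A \emph{twist} on $X$ is a map $X\to S^1\times K(\Q^\times,2)$, classified by $H^1(X;2\Z)\oplus H^2(X;\Q^\times)$. It defines a local system of categories with fiber the category $\Perf(\Q)$ of perfect complexes: the loop in $S^1$ acts by the shift $[2]$, and $\Q^\times$ acts by scalars. Twisted sheaves are glued from ordinary ones by means of these data. The notions above are local, so they apply to twisted sheaves. If $F,G$ have the same twist, then $\mhom(F,G)$ is untwisted.

\begin{lemma}\label{noloc}
If $X$ is connected and the twist is nontrivial on some map $S^2\to X$, then every locally constant twisted sheaf on $X$ is zero.
\end{lemma}
\begin{proof}
Pull back a cohomology sheaf to $S^2$. It is constant on both hemispheres. The two resulting monodromies along the equator are thus trivial, and they differ by a scalar other than $1$. Hence the stalk is zero.
\end{proof}

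\paragraph{Local structure.}
Let $\Lambda\subset S^*X$ be a compact analytic Legendrian submanifold whose projection $p:\Lambda\to X$ has finite fibers. For an open set $U$, let $\cC_\Lambda(U)$ be the category of constructible twisted sheaves on $U$ with $\MS^\infty\subset\Lambda$. Let $\cC_x$ be the category of their germs at $x$, where we trivialize the twist.

\begin{lemma}\label{local}
The category $\cC_x$ has a full exceptional collection formed by the constant sheaf $\Q$ and by mutually orthogonal objects $E_\xi$, $\xi\in p^{-1}(x)$, with $\Hom(\Q,E_\xi)=0$. Here $\MS^\infty(E_\xi)$ is the germ of $\Lambda$ at $\xi$, and $E_\xi$ is simple along it.
\end{lemma}
\begin{proof}
Choose an analytic generating family $f(y,\vartheta)$ for the germ at $\xi$. Since $p$ has finite fibers, $\vartheta=0$ is an isolated singular point of $\{f(x,\cdot)=0\}$. So this hypersurface is transverse to the boundary of a small closed ball $B$. Near $x$, the direct image $E$ of the constant sheaf on $\{f\ge0,\ \vartheta\in B\}$ has the required microsupport and is simple \cite[\S7.5]{KS}. Let $E_\xi$ be the cone of $E_x\otimes\Q\to E$. Its stalk at $x$ is zero.

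If $G_x=0$, then \eqref{sato} gives $\sHom(F,G)_x=\bigoplus_\xi\mhom(F,G)_\xi$. Hence the $E_\xi$ are exceptional and mutually orthogonal. For such $G$, the cone of $\bigoplus_\xi\Hom(E_\xi,G)\otimes E_\xi\to G$ has no microsupport at infinity and has zero stalk, so it is zero. Finally, every germ is an extension of such a $G$ by a constant one.
\end{proof}

\section{Quantization by Sheaves}\label{secq}

In this section, $M$ and $N$ are oriented, $n\ge4$, and $\varphi$ and the metric are analytic. We set $X=N\times M$, with projections $\pi_N,\pi_M$. Let $\Lambda\subset S^*X$ be the Legendrian defined by $\{(\varphi(\zeta),-\zeta)\}$, so that $\Lambda\simeq Y$.

\begin{theorem}\label{quant}
Suppose that $\pi_2(M)\to H_2(M;\Q)$ is nonzero and that $\Lambda\to X$ has finite fibers. Then there is a constructible twisted sheaf $K$ on $X$ with $\MS^\infty(K)=\Lambda$, simple along $\Lambda$, whose identity morphism induces isomorphisms
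\begin{equation}\label{unit}
\Q_M\simeq\pi_{M*}\sHom(K,K),\qquad \Q_N\simeq\pi_{N*}\sHom(K,K).
\end{equation}
\end{theorem}

The proof needs some preparation. Choose a class in $H^2(M;\Z)$ that is nonzero on some $2$-sphere. Let $\alpha$ be the twist obtained from it by the homomorphism $k\mapsto 2^k\in\Q^\times$. Sheaves on $M$ will be twisted by $\alpha$, and sheaves on $N$ by a twist $\beta$ chosen below. Kernels on $M\times M$ and $N\times M$ are twisted by the corresponding differences.

\paragraph{The geodesic flow.}
We call a real number \emph{small} if its absolute value is less than a tenth of the convexity radius of $M$. Near the diagonal of $M\times M$ the twist is canonically trivial, and for $|t|$ below the convexity radius we set
$$
P_t=\Q_{\{\mathrm{dist}\le|t|\}}\quad(t\le0),\qquad P_t=\Q_{\{\mathrm{dist}<t\}}[n]\quad(t>0).
$$
By composition these kernels extend to a one-parameter group, $P_s\circ P_t=P_{s+t}$, with compatible \emph{continuation maps} $P_s\to P_t$ for $s\le t$, see \cite{GKS}. The set $\Sigma_t=\MS^\infty(P_t)$ is the graph of the suitably directed geodesic flow $g_t$. For small $t>0$, the stalks of $P_t\circ F$ are compactly supported cohomology groups of $n$-balls, shifted by $n$. Consequently,
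\begin{equation}\label{conn}
P_t\le-n\qquad\text{for all }t>0 .
\end{equation}
We write $T_tA=A\circ P_t$ for kernels $A$ on $X$. We also set $\Lambda_t=\Lambda\circ\Sigma_t$ and $J_t=\fib(P_0\to P_t)$.

\begin{lemma}\label{null}
The continuation map $P_0\to P_t$ is zero for large $t$.
\end{lemma}
\begin{proof}
Let $F$ be the restriction of $P_\infty=\varinjlim P_t$ to $M\times\{q\}$. By cofinality, the maps $P_{-r}\circ F\to F$ are isomorphisms. So the sections of $F$ over any small closed ball restrict isomorphically to the stalk at its center. Comparing nested balls shows that $F$ is locally constant. Hence $P_\infty=0$ by Lemma~\ref{noloc}.

For small $\delta>0$, the map $P_{2\delta}\to P_t$ defines a cohomology class of $P_t$ over the compact set $\{\mathrm{dist}\le\delta\}$. Cohomology over this set commutes with filtered colimits, so the class vanishes for large $t$. Then $P_\delta\to P_t$ is zero, and so is $P_0\to P_t$.
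\end{proof}

\paragraph{Morphisms between kernels.}
Let $A,B$ be constructible kernels on $X$ with $\MS^\infty(A)\subset\bigcup_a\Lambda_a$ and $\MS^\infty(B)\subset\bigcup_b\Lambda_b$, where $a$ and $b$ run over finite sets of small numbers. Both components of every nonzero covector in $\MS(A)$ are nonzero. Therefore, by \cite[Proposition 5.4.14]{KS}, composition with $A$ has a right adjoint given by the transpose $A^\dagger$ of $A^\vee[n]$. For small $s$, put
$$
\Theta_s=(T_sA)^\dagger\circ B,\qquad \cH(s)=\pi_{M*}\sHom(T_sA,B).
$$
Let $\Theta_{s,q}$ be the restriction of $\Theta_s$ to $M\times\{q\}$, and let $B_r$ be the open ball of radius $r$ about $q$.

\begin{lemma}\label{jump}
We have $\MS^\infty(\Theta_s)\subset\bigcup\Sigma_{b-a-s}$. For small $r>0$,
\begin{equation}\label{balls}
\cH(s-r)_q=\Gamma_{\overline B_r}(\Theta_{s,q}),\qquad \cH(s+r)_q=\Gamma(B_r;\Theta_{s,q})[-n].
\end{equation}
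The continuation map $\cH(s')\to\cH(s)$ is an isomorphism if $[s,s')$ contains none of the numbers $b-a$. Moreover, there is a triangle
\begin{equation}\label{sato2}
\cH(s+0)\longrightarrow\cH(s)\longrightarrow\pi_{M*}\dot\pi_*\mhom(T_sA,B).
\end{equation}
\end{lemma}
\begin{proof}
The first assertion is the standard estimate for a noncharacteristic composition. It shows that $\Theta_s$ is constructible with respect to the diagonal and finitely many distance spheres. This stratification is locally trivial over the second factor. By adjunction, $\cH(s+t)$ is the direct image of $\sHom(P_t,\Theta_s)$ on that factor, which gives \eqref{balls}.

For sufficiently small $r$, the two complexes in \eqref{balls} are the costalk and the shifted stalk of $\Theta_{s,q}$ at $q$. Thus $\cH(s-0)=\cH(s)$ and $\cH(s+0)=\pi_{M*}((T_sA)^\vee\otimes B)$. So \eqref{sato2} follows from \eqref{sato}. If $s$ is none of the $b-a$, then $\Theta_s$ is locally constant near the diagonal, and the continuation maps near $s$ are isomorphisms.
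\end{proof}

\paragraph{Doubling.}
The following result is due to Guillermou \cite[Parts 10, 11]{Gu}; for general positive flows see \cite{NS,KL}.

\begin{proposition}\label{double}
There is a class $o\in H^1(\Lambda;2\Z)\oplus H^2(\Lambda;\pm1)$ with the following property. Suppose that the twist on $X$ pulls back to $o$. Then there are an open cover $U_1,\dots,U_l$ of $X$ and sheaves $G_i\in\cC_\Lambda$, defined near $\overline U_i$ and simple along $\Lambda$, such that for each sufficiently small $\varepsilon>0$ there is a twisted sheaf $D$ on $X$ with
$$
D\simeq G_i\circ J_\varepsilon=\fib(G_i\to T_\varepsilon G_i)\quad\text{on }U_i .
$$
\end{proposition}

The references state this for the trivial twist, so let us recall why the construction allows any twist. By Lemma~\ref{local}, the quotient of $\cC_\Lambda$ by the locally constant sheaves sheafifies to the direct image of a local system of categories on $\Lambda$ with fiber $\Perf(\Q)$. In the untwisted case, this local system is classified by the Maslov class and a relative second Stiefel--Whitney class \cite{Gu,Ji}. The Maslov class is even, since $X$ and $\Lambda$ are orientable. A twist on $X$ adds its pullback to these classes. If the sum is zero, there is a global section of rank one. It is represented on a finite cover by simple sheaves $G_i$ with coherent identifications modulo locally constant sheaves. Composition with $J_\varepsilon$ annihilates locally constant sheaves and has propagation at most $\varepsilon$. Hence the sheaves $G_i\circ J_\varepsilon$ glue over a slightly smaller cover.

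Since $\Lambda\to N$ is $3$-connected, we can choose $\beta$ so that the hypothesis of Proposition~\ref{double} holds. On $\pi_2(M)\simeq\pi_2(\Lambda)\simeq\pi_2(N)$, the values of $\alpha$ and $\beta$ then agree up to sign. So $\beta$ is also nontrivial on a $2$-sphere.

We take $\varepsilon$ such that $(l+5)\varepsilon$ is small, the sets $U_i$ still cover $X$ after shrinking by $(l+5)\varepsilon$, and $g_{k\varepsilon}\ne\id$ for all $k\ge1$. By analyticity, distinct $\Lambda_{k\varepsilon}$ meet in nowhere dense subsets. When finitely many of them are under consideration, a point lying on only one is called \emph{generic}. Put $D_k=T_{k\varepsilon}D$. This sheaf is simple along $\MS^\infty(D_k)=\Lambda_{k\varepsilon}\sqcup\Lambda_{(k+1)\varepsilon}$.

\begin{lemma}\label{ext}
\begin{itemize}
\item[$(i)$] $\Hom(D_0,D_1)=\Hom(D_0,D_2)=0$ and $H^0\Hom(D_0,D_0)=\Q$.
\item[$(ii)$] There is a morphism $e:D_1\to D_0[1]$ that is a microlocal isomorphism along $\Lambda_\varepsilon$.
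\item[$(iii)$] $\Hom(D_k,D_0)\ge n-1$ for all $k\ge2$.
\end{itemize}
\end{lemma}
\begin{proof}
1. For small $t\ge\varepsilon$, the map $\Hom(P_\varepsilon,P_t)\to\Hom(P_0,P_t)$ is an isomorphism, both sides being the cohomology of $M$. Thus $\Hom(J_\varepsilon,P_t)=0$, and the continuation map $J_\varepsilon\to J_\varepsilon\circ P_\varepsilon$ is zero. It follows that for $0\le k<l$ the map $D_k\to D_{k+1}$ is zero on each of the shrunken sets $U_i$. If two composable morphisms vanish on open sets $U$ and $V$ respectively, then their composition vanishes on $U\cup V$. Hence $D_0\to D_l$ is zero.

2. We apply Lemma~\ref{jump} with $A=B=D$. The continuation maps of $\cH$ are isomorphisms away from $-\varepsilon,0,\varepsilon$, while those of length $l\varepsilon$ are zero. Therefore,
\begin{equation}\label{zero}
\cH(s)=0\qquad\text{for small $s$ with }s\le-\varepsilon\text{ or }s>\varepsilon .
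\end{equation}
The local description of $D$ shows that, off the zero section, $\mhom(D_{-1},D_0)=\mathcal L[1]$ on $\Lambda_0$ and $\mhom(D_1,D_0)=\mathcal L'[-1]$ on $\Lambda_\varepsilon$. Here $\mathcal L,\mathcal L'$ are local systems of rank one in degree zero. Let $\varpi:Y\to M$ be the projection. Then \eqref{sato2} and \eqref{zero} give
$$
\cH(s)=\varpi_*\mathcal L\quad(-\varepsilon<s\le0),\qquad \cH(s)=\varpi_*\mathcal L'[-1]\quad(0<s\le\varepsilon).
$$
In particular, $\cH(s)\ge0$ for all small $s$. The identity of $D$ is a nonzero section of $\mathcal L$, so $\mathcal L$ is trivial. Together with \eqref{zero}, this proves $(i)$.

3. Take global sections in \eqref{sato2} for $A=D_0$, $B=D_{-1}$ and $s=0$. The first term is $\Hom(T_{\varepsilon+0}D,D)=0$. Hence $\Hom(D_0,D_{-1}[1])=\Gamma(Y;\mathcal L^\vee)$. A nonzero section of $\mathcal L^\vee$ gives a microlocal isomorphism along $\Lambda_0$. Applying $T_\varepsilon$, we get $(ii)$.

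4. We return to $A=B=D$ and claim that $\Theta_\varepsilon\ge-1$. We have $\MS^\infty(\Theta_\varepsilon)\subset\Sigma_0\cup\Sigma_{-\varepsilon}\cup\Sigma_{-2\varepsilon}$. For $0<r<3\varepsilon$, $r\ne\varepsilon,2\varepsilon$, the equalities \eqref{balls} and \eqref{zero} give
$$
\Gamma(B_r;\Theta_{\varepsilon,q})=0,\qquad\text{and hence}\qquad \Gamma(\partial B_r;\Theta_{\varepsilon,q})=\cH(\varepsilon-r)_q[1]\ge-1 .
$$
So the stalk at $q$ is zero. The sphere $\partial B_r$ is simply connected, and $\Theta_{\varepsilon,q}$ is locally constant on it. Its lowest cohomology sheaf therefore contributes to the global cohomology, and the stalks on $\partial B_r$ are $\ge-1$. For $r>2\varepsilon$ they vanish by \eqref{zero}, so $\Theta_{\varepsilon,q}=0$ outside $\overline B_{2\varepsilon}$. Along the spheres of radii $\varepsilon$ and $2\varepsilon$, the microsupport contains at most one of the two conormal directions. So the stalks there agree with the nearby stalks on one side. This proves the claim.

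By adjunction, $\Hom(D_k,D_0)=\Hom(P_{(k-1)\varepsilon},\Theta_\varepsilon)$. Now $(iii)$ follows from the claim and \eqref{conn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quant}]
We construct $K$ as a solution of the equation $K\circ J_\varepsilon\simeq D$.

\paragraph{1. Gluing the doubles.}
We define sheaves $0=F_0\to F_1=D_0\to F_2\to\cdots$ with triangles $F_m\to F_{m+1}\to D_m$ and with
$$
\MS^\infty(F_m)\subset\Lambda_0\cup\Lambda_{m\varepsilon}.
$$
Suppose that $F_m$ is given. The obstruction to lifting $T_{(m-1)\varepsilon}e:D_m\to D_{m-1}[1]$ to $F_m[1]$ lies in $H^2\Hom(D_m,F_{m-1})$. The sheaf $F_{m-1}$ is an iterated extension of $D_0,\dots,D_{m-2}$, and $n-1\ge3$. So this group is zero by Lemma~\ref{ext}$(iii)$. Let $F_{m+1}$ be the fiber of a lift. The lift is a microlocal isomorphism at the generic points of $\Lambda_{m\varepsilon}$. Since microsupports have pure dimension, we get $\MS^\infty(F_{m+1})\subset\Lambda_0\cup\Lambda_{(m+1)\varepsilon}$. We set
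$$
K=\varinjlim F_m .
$$

\paragraph{2. Proof of $K\circ J_\varepsilon\simeq D$.}
By Lemma~\ref{jump} with $A=B=F_2$, continuation gives an isomorphism $\Hom(F_2,F_2)\simeq\Hom(T_{-\varepsilon}F_2,F_2)$. So the continuation map $c:F_2\to T_\varepsilon F_2$ is nonzero. By Lemma~\ref{ext}$(i)$, we have $\Hom(F_2,T_\varepsilon F_2)=\Hom(D_1,D_1)$. Thus $c$ is a nonzero multiple of the composition $F_2\to D_1\to T_\varepsilon F_2$. Taking fibers, we obtain a triangle
$$
D_0\longrightarrow F_2\circ J_\varepsilon\longrightarrow D_2[-1].
$$
For $m\ge2$, let $C_m$ be the cone of the resulting map $D_0\to F_m\circ J_\varepsilon$. We show by induction that $C_m\simeq D_m[-1]$ and that $C_m\to C_{m+1}$ is zero.

Lemma~\ref{ext}$(i)$ gives $D_m\circ J_\varepsilon\simeq D_m\oplus D_{m+1}[-1]$. So there is a triangle
$$
C_m\longrightarrow C_{m+1}\longrightarrow D_m\oplus D_{m+1}[-1]\stackrel{\partial}{\longrightarrow}C_m[1]\simeq D_m .
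$$
The set $\MS^\infty(C_{m+1})$ lies in the union of the $\Lambda_{k\varepsilon}$ with $k=0,1,m+1,m+2$. Hence $C_{m+1}$ and $D_{m+1}$ are microlocally zero at a generic point of $\Lambda_{m\varepsilon}$. The component $D_m\to D_m$ of $\partial$ is therefore nonzero, and it is invertible by Lemma~\ref{ext}$(i)$. Both assertions follow. We conclude that $\varinjlim C_m=0$, that is, $K\circ J_\varepsilon\simeq D$.

\paragraph{3. Constructibility and microsupport.}
By Lemma~\ref{null}, $P_0$ is a direct summand of $J_{m\varepsilon}$ for some $m$. So $K$ is a direct summand of $K\circ J_{m\varepsilon}$, which is an iterated extension of $D_0,\dots,D_{m-1}$. Hence $K$ is constructible and $\MS^\infty(K)\subset\bigcup_{k=0}^m\Lambda_{k\varepsilon}$.

Let $k$ be the largest index for which $\MS^\infty(K)$ contains a generic point of $\Lambda_{k\varepsilon}$. Then some generic point of $\Lambda_{(k+1)\varepsilon}$ lies in $\MS^\infty(T_\varepsilon K)$ but not in $\MS^\infty(K)$. It thus lies in $\MS^\infty(D)$, which forces $k=0$. So $\MS^\infty(K)\subset\Lambda$. The triangle $D\to K\to T_\varepsilon K$ now shows that $K$ is simple along $\Lambda$.

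\paragraph{4. Proof of \eqref{unit}.}
We apply Lemma~\ref{jump} with $A=B=K$. The sheaf $\Theta_{0,q}$ is locally constant on $M\setminus\{q\}$. It vanishes there by Lemma~\ref{noloc}, because a $2$-sphere can be moved off $q$. So its stalk and costalk at $q$ are the same complex $V$ with finite dimensional cohomology. Then \eqref{sato2} becomes
$$
V[-n]\longrightarrow V\longrightarrow\Gamma(S^{n-1};\Q).
$$
Let $a\le b$ be the lowest and highest degrees of $H^*(V)$. The third term then has nonzero cohomology in degrees $a$ and $b+n-1$. Hence $a=b=0$ and $V=\Q$, spanned by the identity. This is the first isomorphism in \eqref{unit}. The argument used only \eqref{sato} and Lemma~\ref{noloc}. Since $\beta$ is nontrivial on a $2$-sphere, it also applies to the transpose of $K$, and gives the second isomorphism.
\end{proof}

\section{The $L$-Class of a Simple Sheaf}

\paragraph{Self-dual sheaves.}
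Fix an integer $d$. For a compact subanalytic set $Z$, let $\cD(Z)$ be the category of untwisted constructible sheaves on $Z$. For an open subanalytic $\Omega\subset Z$, put $\cD(\Omega)=\cD(Z)/\cD(Z\setminus\Omega)$. We equip these categories with the duality $\sHom(\,\cdot\,,\omega[-d])$, where $\omega$ is the dualizing complex. A $\Q$-linear stable $\infty$-category with duality has an $L$-theory spectrum \cite{C9}. We denote its rationalization by $\bL$. The group $\pi_j\bL(\Perf\Q)$ is $\Q$, given by the signature, if $4\mid j$, and it is zero otherwise.

The functor $Z\mapsto\bL\cD(Z)$ is a homology theory. This is shown in \cite{Wo} for polyhedra, and the proof for subanalytic sets is the same: excision is the localization theorem, and the cobordisms $F\boxtimes\Q_{[0,1]}$ give homotopy invariance. By assembly \cite{WW}, there is therefore a natural equivalence
\begin{equation}\label{hom}
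\bL\cD(\Omega)\simeq\bigoplus_{k\in\Z}\Gamma(\Omega;\omega[4k-d]).
\end{equation}
So a sheaf $P$ with a perfect symmetric pairing $P\otimes P\to\omega[-d]$ has $L$-classes
$$
\ell_k(P)\in H^{BM}_{d-4k}(\Omega;\Q),\qquad \ell(P)=\sum_k\ell_k(P),
$$
see \cite{CS,Wo}. They commute with open restrictions and proper direct images. For the constant sheaf on a closed oriented $d$-manifold, $\ell$ is Poincar\'e dual to the Hirzebruch class $L$. Where $P$ is locally constant on a $d$-manifold, the multiplicity of $\ell_0(P)$ is the signature of the stalk.

\paragraph{The $L$-class formula.}
Let $X$ be a closed connected oriented manifold of dimension $d$. Let $\Lambda\subset S^*X$ be a compact connected analytic Legendrian submanifold whose projection has finite fibers. Denote the cone over $\Lambda$ by $\widehat\Lambda$, and let
$$
X\stackrel{i}{\longrightarrow}S=X\cup\widehat\Lambda\stackrel{j}{\longleftarrow}\widehat\Lambda
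$$
be the inclusions.

\begin{theorem}\label{RR}
Let $K$ be a constructible twisted sheaf with $\MS^\infty(K)=\Lambda$ that is simple along $\Lambda$. Let $P=\mhom(K,K)$, and let $1\in H^0(S;P)$ be the identity. Then there is a perfect symmetric pairing $b:P\otimes P\to\omega_S[-d]$ such that the cycle $b(1,1)\in H_d^{BM}(S;\Q)$ has multiplicity $\pm1$ on $\widehat\Lambda$ and
\begin{equation}\label{RRf}
\ell(P)=\gamma\cap b(1,1)\qquad\text{for some }\gamma\in H^*(S;\Q).
\end{equation}
\end{theorem}

For comparison, a closed Lagrangian submanifold of $T^*X$ has rational Pontryagin classes pulled back from $X$. Formula \eqref{RRf} says that a simple sheaf behaves in the same way. The proof rests on the fact that $\ell(\mhom(F,F))$, although quadratic in appearance, is additive in $F$.

\paragraph{From $K$-theory to $L$-theory.}
For a small stable $\infty$-category $\cC$, let $\bK(\cC)$ be the rationalized connective $K$-theory of its idempotent completion. Let $\cC^e=\cC^{op}\otimes\cC\otimes\Perf(\Q)$, with the idempotent complete tensor product. This category is generated by pairs $(F,G)$, with
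$$
\Hom((F,G),(F',G'))=\Hom(F',F)\otimes\Hom(G,G')\otimes\Q .
$$
It carries the duality $(F,G)\mapsto(G,F)$.

\begin{lemma}\label{KtoL}
$(i)$ There is a natural map of spectra $\nu:\bK(\cC)\to\bL(\cC^e)$ that takes $[F]$ to the class of the self-dual object $(F,F)$.

$(ii)$ Let $\cC$ be the local system of categories defined by a twist. Then the resulting morphism $\nu$ of local systems of spectra is zero on the connective cover $\tau_{\ge1}\bK(\cC)$.
\end{lemma}
\begin{proof}
$(i)$ The functor $\cC\mapsto\bL(\cC^e)$ is Morita invariant and preserves filtered colimits. Let $\cC$ have a semiorthogonal decomposition into $\mathcal A,\mathcal B$ with $\Hom(\mathcal A,\mathcal B)=0$. Omitting the factor $\Perf(\Q)$, we get a semiorthogonal decomposition of $\cC^e$ into
$$
\mathcal B^{op}\otimes\mathcal A,\qquad \mathcal A^e\times\mathcal B^e,\qquad \mathcal A^{op}\otimes\mathcal B ,
$$
with no morphisms from left to right. The duality preserves the middle term and interchanges the outer ones. Isotropic reduction \cite[II, \S3.2]{C9} gives $\bL(\cC^e)\simeq\bL(\mathcal A^e)\oplus\bL(\mathcal B^e)$. So our functor is an additive invariant in the sense of \cite{BGT}.

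By the main theorem of that paper, natural maps from $K$-theory to an additive invariant correspond to elements of its value on finite spectra. We take the unit form in $\pi_0\bL(\Perf\Q)$. The formula for $\nu[F]$ follows by naturality for the functor that takes the sphere spectrum to $F$.

$(ii)$ It suffices to treat the universal twist on $S^1\times K(\Q^\times,2)$. We may regard $\nu$ as an additive invariant with values in arrows of spectra. On any additive invariant, the shift $[2]$ acts as the identity, naturally in the category. So our local system of arrows is pulled back from $K(\Q^\times,2)$.

This space is simply connected, and its rational homology lies in even degrees. The homotopy groups of $\bL(\Perf\Q)$ also lie in even degrees. On the other hand, $K_j(\Q)\otimes\Q=0$ for even $j>0$ by Borel's theorem \cite{Bo}. So the homotopy groups of $\tau_{\ge1}\bK(\Perf\Q)$ lie in odd degrees. Hence all the obstruction groups $H^a(K(\Q^\times,2);\Hom(\pi_j\bK,\pi_{j+a}\bL))$ with $j\ge1$ vanish. The corresponding spectral sequence degenerates by parity, and the morphism is zero.
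\end{proof}

\begin{proof}[Proof of Theorem~\ref{RR}]
Let $\Omega$ run over the open subsets of $T^*X$ that are subanalytic in the radial compactification. With $\pi:T^*X\to X$ the projection, we consider the presheaf of categories
$$
\cC(\Omega)=\cC_\Lambda(\pi\Omega)\big/\{F\mid\MS(F)\cap\Omega=\emptyset\}.
$$
Its stalk at $x\in X$ is $\cC_x$, and its stalks outside $S$ are zero. By Lemma~\ref{local}, its stalk at a point of $\widehat\Lambda$ is $\Perf(\Q)$, generated by $K$. The functor $\mhom$ induces exact functors
\begin{equation}\label{mu}
\cC(\Omega)^e\longrightarrow\cD(S\cap\Omega),
\end{equation}
natural in $\Omega$.

\paragraph{1. The pairing.}
By \cite[Proposition 8.4.14]{KS}, the Verdier dual of $\mhom(F,G)$ is $\mhom(G,F)[d]$. This isomorphism is built from the six operations near the diagonal of $X\times X$, where the twists cancel. So we have perfect pairings
$$
b_{F,G}:\mhom(F,G)\otimes\mhom(G,F)\longrightarrow\omega_S[-d],
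$$
natural in $F,G,\Omega$ at the level of $\infty$-categories. Such natural pairings form a rational spectrum, on which $\Z/2$ acts by transposition. Write $b^t=b\circ(\rho\otimes1)$, where $\rho$ is a natural automorphism of $\mhom$.

We claim that $1+\rho$ is invertible. It suffices to check this on the stalks of $j^*\mhom$ and of $i^!\mhom$. In each case, the pairs $(F,G)$ for which it holds form a thick subcategory in each variable. On $\widehat\Lambda$ we may therefore take $F=G=K$. The stalk of $i^!\mhom(F,G)$ is $(F^\vee)_x\otimes G_x$. Every germ $G$ is an extension of a constant germ and a germ with $G_x=0$, and likewise for $F^\vee$. So here we may take $F=G=\Q$. In both cases $\mhom(F,F)$ is a constant sheaf of rank one in degree zero. Every pairing on such a sheaf is symmetric, so $\rho=1$ there. This proves the claim.

We may thus replace $b$ by the perfect pairing $(b+b^t)/2$. Since $2$ is invertible, it lifts to a homotopy fixed point of $\Z/2$. This makes \eqref{mu} a duality preserving functor, naturally in $\Omega$. We rescale $b$ so that, for a rank one constant sheaf, it is given by the orientation of $X$.

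\paragraph{2. The top class.}
We show that
\begin{equation}\label{top}
\ell_0(P)=b(1,1).
\end{equation}
Both sides are cycles of top dimension, so it suffices to compare their multiplicities on a dense open set. Near a general point of $X$, the sheaf $K$ is constant with some stalk $V$. By naturality, $b$ is the supertrace form on $\Hom(V,V)$ there. Both its signature and $b(1,1)$ equal the Euler characteristic of $V$.

Near a point where $\Lambda\to X$ is an immersion, $K$ is microlocally a shift of the constant sheaf $E$ on a closed half-space. The sheaf $\mhom(E,E)$ is constant on the topological manifold $\MS(E)$. So $b_{E,E}$ has multiplicity $\pm1$ on its conormal part, as it does on the half-space. As $\widehat\Lambda$ is connected, $b_{K,K}$ is a rank one form with value $\pm1$ everywhere on it. This proves \eqref{top}.

\paragraph{3. The $K$-theory sheaf.}
Let $\cK$ be the sheaf of spectra on $S$ associated with $\Omega\mapsto\bK(\cC(\Omega))$. Composing $\nu$, \eqref{mu} and \eqref{hom} and sheafifying, we obtain morphisms
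$$
\lambda_k:\cK\longrightarrow\omega_S[4k-d],\qquad \lambda_k[K]=\ell_k(P).
$$
The same construction with the empty Legendrian gives a sheaf $i_*\cK_X$, where $\cK_X$ is the local system of Lemma~\ref{KtoL}$(ii)$. It comes with a map $i_*\cK_X\to\cK$. The functor $V\mapsto V\otimes K$ identifies $j^*\cK$ with the constant sheaf $\bK_\Q$ with stalk $\bK(\Perf\Q)$. Under this identification, the section $[K]$ corresponds to $1$.

We claim that
\begin{equation}\label{seq}
i_*\cK_X\longrightarrow\cK\longrightarrow j_*\bK_\Q
\end{equation}
is a fiber sequence. This is clear on $\widehat\Lambda$. At $x\in X$, the stalk of the last term is a sum of copies of $\bK(\Perf\Q)$ indexed by $p^{-1}(x)$. Since $K$-theory commutes with filtered colimits, the middle stalk is $\bK(\cC_x)$. So the claim follows from Lemma~\ref{local} and the additivity of $K$-theory.

\paragraph{4. Removing the higher $K$-groups.}
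Let $\cK_1$ be the cofiber of $i_*\tau_{\ge1}\cK_X\to\cK$. By Lemma~\ref{KtoL}$(ii)$ and the naturality of $\nu$, each $\lambda_k$ factors through $\cK_1$. We have $\pi_0\cK_X=\Q_X$, so \eqref{seq} yields a fiber sequence $i_*\Q_X\to\cK_1\to j_*\bK_\Q$. Pulling it back along the unit $j_*\Q\to j_*\bK_\Q$, we get a fiber sequence
$$
i_*\Q_X\longrightarrow\cK_0\longrightarrow j_*\Q_{\widehat\Lambda}
$$
and morphisms $\lambda_k':\cK_0\to\omega_S[4k-d]$. The image of $[K]$ in $j_*\bK_\Q$ is $1$. So its image in $\cK_1$ lifts to a section $\kappa$ of $\cK_0$, and $\lambda_k'(\kappa)=\ell_k(P)$ for all $k$.

The morphism $\lambda_0':\cK_0\to\omega_S[-d]$ is an isomorphism. Indeed, by Steps 1 and 2, the maps $i^!\lambda_0':\Q_X\to\omega_X[-d]$ and $j^*\lambda_0':\Q_{\widehat\Lambda}\to\omega_{\widehat\Lambda}[-d]$ both take $1$ to an orientation. By Verdier duality, we can therefore define
$$
\gamma_k=\lambda_k'\circ(\lambda_0')^{-1}\in H^0\Hom(\omega_S,\omega_S[4k])=H^{4k}(S;\Q).
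$$
Evaluating at $\kappa$ gives $\ell_k(P)=\gamma_k\cap\ell_0(P)$. In view of \eqref{top}, this is \eqref{RRf}.
\end{proof}

\section{Proof of the Vanishing Theorem}

By \eqref{AW}, it suffices to show that the Pontryagin numbers of $W_\varphi$ vanish. For odd $n$ there are none, so we assume that $n\ge4$. All coefficients in this section are rational, and $d=2n$. We first treat case $(a)$.

\paragraph{Reductions.}
Pontryagin numbers are multiplicative under finite covers. So we may assume that $M$ and $N$ are oriented and that $\pi_2(M)\to H_2(M)$ is nonzero. We choose analytic structures and an analytic metric.

By Thom transversality, a small Legendrian perturbation of $\Lambda$ has local generating families whose fiberwise critical points all have finite multiplicity. This is an open condition, and it implies that $\Lambda\to X$ has finite fibers. After a further small perturbation, $\Lambda$ is also analytic \cite[Chapter 6]{CE}. The perturbed Legendrian is still the graph of a homogeneous canonical transformation, isotopic to $\varphi$. So we may assume the hypotheses of Theorem~\ref{quant}. Let $K$ be the sheaf it provides, and let $S,P,b$ be as in Theorem~\ref{RR}.

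\paragraph{A correspondence between $W_\varphi$ and $W_{\id}$.}
We write $W_\varphi=T^*N\cup C$ and $W_{\id}=T^*M\cup C$, where $C$ is the attached copy of $T^*M$. Consider the compact subanalytic set
$$
Z=(N\times M)\cup\{(c,c)\mid c\in C\}\subset W_\varphi\times W_{\id}.
$$
It is the union of the open subsets $S$ and $C$, which meet in $\widehat\Lambda$. On $\widehat\Lambda$, the section $1$ identifies $P$ with $\Q$, and $b$ is an orientation. We extend $(P,1,b)$ to $Z$ by the constant sheaf on the oriented manifold $C$, keeping the same notation.

Let $\rho:Z\to W$ be either of the projections, where $W=W_\varphi$ or $W=W_{\id}$. Then the section $1$ induces an isomorphism
\begin{equation}\label{push}
\Q_W\simeq\rho_*P .
\end{equation}
Over $C$ this is clear. Over the remaining zero section it is \eqref{unit}, by proper base change. The pairing induced on $\Q_W$ is the one given by the orientation $[W]=\rho_*b(1,1)$. Hence
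\begin{equation}\label{pushL}
\rho_*\ell(P)=L(W)\cap[W].
\end{equation}

By \eqref{push}, the $H^*(Z)$-module $H=H^*(Z;P)$ is generated by $1$. We regard it as a quotient ring of $H^*(Z)$. Then \eqref{push} gives ring isomorphisms
\begin{equation}\label{ring}
H^*(W_\varphi)\simeq H\simeq H^*(W_{\id}).
\end{equation}
They respect the fundamental classes, since both of these are given by evaluation on $b(1,1)$.

\paragraph{Comparison of the $L$-classes.}
Consider the morphism $t=b(\,\cdot\,,1):P\to\omega_Z[-d]$. By Theorem~\ref{RR}, the restriction of $\ell(P)$ to $S$ is $t(\gamma\cdot1)$. Since $t$ is an isomorphism on $C$, its cone is supported in the compact set $N\times M\subset S$. So the cone has the same cohomology over $Z$ as over $S$, and $\ell(P)$ maps to zero in this cohomology. It follows that $\ell(P)=t(h)$ for some $h\in H$.

For either projection, write $h=\rho^*(h_W)\cdot1$ with $h_W\in H^*(W)$. By \eqref{pushL} and the projection formula,
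$$
L(W)\cap[W]=\rho_*\bigl(\rho^*h_W\cap b(1,1)\bigr)=h_W\cap[W].
$$
Thus $h_W=L(W)$ in both cases, so \eqref{ring} takes $L(W_\varphi)$ to $L(W_{\id})$. The rational Pontryagin classes are universal polynomials in the components of $L$. Hence $W_\varphi$ and $W_{\id}$ have the same Pontryagin numbers. These are zero, since $W_{\id}$ is a boundary. This proves the theorem in case $(a)$.

\paragraph{Case $(b)$.}
Let $\varphi$ be the lift of a diffeomorphism $f$ over an open set $U$, and put $V=S^2\times S^{n-2}$. We form $M'=M\#V$ along a ball in $U$, and $N'=N\#V$ along the image of this ball under $f$. Then $\varphi$ extends by the identity over the new summand to a homogeneous canonical transformation $\varphi':T_0^*M'\to T_0^*N'$.

Over $U$, the manifold $W_\varphi$ is the sphere bundle $S(T^*U\oplus\R)$. The manifold $W_{\varphi'}$ is the fiber sum of $W_\varphi$ and $S(T^*V\oplus\R)$ along one fiber. A fiber sum is oriented cobordant to the disjoint union, and the second manifold is a boundary. So $W_\varphi$ and $W_{\varphi'}$ have the same Pontryagin numbers. As $M'$ satisfies condition $(a)$, these numbers vanish. This finishes the proof of Theorem~\ref{main}. \qed

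\end{document}
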